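\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{defns}{Definitions}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Coincidences of commuting maps, split $n$-valued maps and the case of the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Two commuting self-maps of a compact interval always have a coincidence. Horn conjectured in 1970 that this remains true for every compact convex subset of a Banach space. We show that it is false for the $2$-disc, and for every compact convex set of dimension at least two. More precisely, for each $n\geq 2$, we construct a split $n$-valued map of a dendrite, and hence of the disc, whose $n$ branches commute. It is obtained from a map of a half-line into a compact subset of a configuration space. For discs of dimension at least three, we also give smooth examples. The corresponding question for finite trees is not settled here.
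\end{abstract}

\section{Introduction}\label{sec:intro}

The fixed point theory of commuting maps has been studied since the 1950s; accounts of its history are given in~\cite{Br,Mc}. Boyce~\cite{Boy} and Huneke~\cite{Hu} showed that two commuting self-maps $f$ and $g$ of $[0,1]$ need not have a common fixed point. They do however have a \emph{coincidence}, that is, a point $x$ for which $f(x)=g(x)$. Otherwise we could suppose that $f<g$, and $g$ would send the largest fixed point of $f$ to a larger one. This paper is concerned with the extension of this fact to other spaces. All spaces will be metric, maps between them will be continuous, and $\D^k$ will denote the closed $k$-dimensional disc.

\begin{defns}
Let $X$ be a space, and let $n\geq 2$.
\begin{enumerate}[(a)]
\item A \emph{split $n$-valued map} of $X$ is a multifunction $x\mapsto\{f_1(x),\ldots,f_n(x)\}$, where $f_1,\ldots,f_n$ are self-maps of $X$, no two of which have a coincidence. We call the $f_i$ its \emph{branches}, and we say that it is \emph{commutative} if $f_i\circ f_j=f_j\circ f_i$ for all $i$ and $j$.
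\item The space $X$ has the \emph{coincidence property} if any two commuting self-maps of $X$ have a coincidence, or equivalently, if $X$ admits no commutative split $2$-valued map.
\item A \emph{dendrite} is a compact, connected, locally connected space that contains no simple closed curve.
\end{enumerate}
\end{defns}

Since every map commutes with the identity, the coincidence property implies the fixed point property. Horn~\cite{Ho} conjectured that compact convex subsets of Banach spaces have the coincidence property, which would strengthen the theorems of Brouwer and Schauder. The case of the disc has become a well-known question in its own right~\cite{MO}, and the problem has also been raised for trees and other continua, see~\cite{HH,Mc}. To the best of our knowledge, it has remained open both for $\D^2$ and for dendrites.

The closest earlier results come from continuum theory. Bellamy~\cite{Be} constructed a tree-like continuum without the fixed point property. Oversteegen and Rogers~\cite{OR}, and later Hern\'andez-Guti\'errez and Hoehn~\cite{HH}, obtained such continua from sequences of finite trees $T_i$ and coincidence-free pairs $f_i,g_i\colon T_{i+1}\to T_i$ satisfying $f_i\circ g_{i+1}=g_i\circ f_{i+1}$. In these constructions the trees change with $i$, so one does not obtain commuting self-maps of a tree or of a dendrite.

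Gon\c{c}alves and Guaschi~\cite{GG} treat a split $n$-valued map as a single map into the configuration space
\[
F_n(X)=\{(x_1,\ldots,x_n)\in X^n \mid x_i\neq x_j \text{ if } i\neq j\},
\]
they express the removal of fixed points as a problem of lifting to a configuration space, and when the values of a map cannot be labelled consistently, they pass to a covering space on which they can. Our construction may be described in similar terms. The tent maps of $[0,1]$ commute, but no $n$-tuple of them takes its values in $F_n([0,1])$. On the line, which covers $[0,1]$ by folding at the integers, they become multiplications by integers, and there the values that collide may be given distinct labels. This yields a map of a half-line into the configuration space of a larger space $X$, which then descends to $X$. In~\cite{GG} the lifting problem is posed up to homotopy, and is governed by braid groups. Homotopies do not preserve commutativity, so here we change the space instead of the maps, and the difficulty is to ensure that $X$ is a dendrite. Our main result is the following.

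\begin{thm}\label{th:dendrite}
For all $n\geq 2$, there exists a dendrite that admits a commutative split $n$-valued map. The dendrite may be taken to be a compact real tree, and the branches to be surjective and Lipschitz.
\end{thm}

Two ingredients of the proof are borrowed from continuum theory. The idea of starting with multiplication by $2$ and by $6$, and of removing the remaining fixed point by splitting an end point, is due to Bellamy~\cite{Be}. The integer $2\prod_{k<n}(4^k-1)$, which replaces $6$ if $n>2$, comes from Minc's variant of that example~\cite{Mi}. We add a system of small folds that is invariant under all of the branches. These folds allow us to carry out all the splittings in a single locally connected space without creating loops.

Theorem~\ref{th:dendrite} answers the question for the disc, and shows exactly when Horn's conjecture holds.

\begin{thm}\label{th:disc}
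Let $n\geq 2$. Every space that contains a subspace homeomorphic to $\D^2$ admits a commutative split $n$-valued map. In particular, there exist maps $f,g\colon\D^2\to\D^2$ such that $f\circ g=g\circ f$ and $f(x)\neq g(x)$ for all $x\in\D^2$.
\end{thm}

\begin{cor}\label{cor:horn}
A non-empty compact convex subset of a Banach space has the coincidence property if and only if it is a point or a segment.
\end{cor}

The $2$-disc is the essential case. In higher dimensions there is a much shorter argument, based on a construction of Conner and Floyd~\cite{CF}, and it produces smooth maps.

\begin{prop}\label{prop:smooth}
If $n\geq 2$ and $k\geq 3$, then $\D^k$ admits a commutative split $n$-valued map whose branches are of class $C^\infty$.
\end{prop}

We do not know whether there are smooth examples on $\D^2$. Our construction uses infinitely many folds and splittings, and it does not decide whether finite trees, such as the simple triod, have the coincidence property.

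The rest of the paper consists of four sections. In Section~\ref{sec:gen}, we reduce Theorem~\ref{th:dendrite} to the construction of a suitable pseudo-metric on a half-line. In Section~\ref{sec:fold}, we fold the line onto a real tree, and we locate the coincidences of the multiplications on this tree. In Section~\ref{sec:split}, we remove these coincidences, and we prove Theorems~\ref{th:dendrite} and~\ref{th:disc} and Corollary~\ref{cor:horn}. Proposition~\ref{prop:smooth} is proved in Section~\ref{sec:smooth}.

\section{Generalities on commutative $n$-valued maps and real trees}\label{sec:gen}

In Section~\ref{sec:crit}, we give a criterion for commuting functions to induce a split $n$-valued map. In Section~\ref{sec:trees}, we recall the facts about trees that we shall need.

\subsection{A criterion in terms of configuration spaces}\label{sec:crit}

If $d$ is a pseudo-metric on a set $L$, the \emph{completion} of $(L,d)$ is obtained by identifying points at distance zero and completing the resulting metric space. It is compact if $d$ is totally bounded.

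\begin{prop}\label{prop:crit}
Let $d$ be a totally bounded pseudo-metric on a non-empty set $L$, let $X$ be the completion of $(L,d)$, and let $\theta\colon L\to X$ be the natural function. Let $\alpha_1,\ldots,\alpha_n\colon L\to L$ be pairwise commuting functions that are Lipschitz for $d$. Then there exist pairwise commuting Lipschitz maps $f_1,\ldots,f_n\colon X\to X$ such that $f_i\circ\theta=\theta\circ\alpha_i$, and the following conditions are equivalent:
\begin{enumerate}[(a)]
\item $f_1,\ldots,f_n$ are the branches of a split $n$-valued map.
\item The image of $\Theta=(\theta\circ\alpha_1,\ldots,\theta\circ\alpha_n)\colon L\to X^n$ lies in a compact subset of $F_n(X)$.
\item $\inf_{t\in L}d(\alpha_i(t),\alpha_j(t))>0$ for all $i\neq j$.
\end{enumerate}
\end{prop}

\begin{proof}
Each $\alpha_i$ induces a Lipschitz self-map of the dense subset $\theta(L)$, which extends uniquely to $X$. The extensions commute because they do so on $\theta(L)$. Since $X$ is compact, the image of $(f_1,\ldots,f_n)\colon X\to X^n$ is the closure of $\Theta(L)$. Each of the three conditions says that this compact set is contained in $F_n(X)$.
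\end{proof}

\subsection{Tree pseudo-metrics and dendrites}\label{sec:trees}

Given a pseudo-metric $d$ and a basepoint $o$, the \emph{Gromov product} of two points is $(s|t)=\frac12(d(o,s)+d(o,t)-d(s,t))$. We call $d$ a \emph{tree pseudo-metric} if
\begin{equation}\label{eq:tree}
(s|t)\geq\min\{(s|u),(u|t)\}\quad\text{for all $s$, $t$ and $u$.}
\end{equation}
This condition passes to pointwise limits of pseudo-metrics and to completions. A \emph{real tree} is a metric space in which any two distinct points are joined by a unique arc, this arc being isometric to an interval. We will use the following classical results.
\begin{enumerate}
\item[(T1)] Condition~\eqref{eq:tree} does not depend on $o$, and a metric space is a real tree if and only if it is connected and satisfies~\eqref{eq:tree}~\cite[Chapter~3]{Ev}.
\item[(T2)] Every dendrite embeds in the plane~\cite[Chapter~X]{Na}, and is a retract of any metric space that contains it~\cite[Chapter~V, Section~13]{Bor}.
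\end{enumerate}
The balls of a real tree are connected, so a compact real tree is a dendrite.

\section{Folding the real line}\label{sec:fold}

In this section, we define a first tree pseudo-metric $d_0$ on $\R$. Here and in Section~\ref{sec:split}, we fix $n\geq 2$, and we set:
\[
M=2\prod_{k=1}^{n-1}(4^k-1),\qquad \eps=\frac{1}{M^2+1},\qquad
S=\{2^jM^r \mid j,r\in\Z,\ j\geq 0,\ r\geq 4j+8\}.
\]
Thus $M$ is even, $M\geq 6$, and both $2^k-1$ and $2^k+1$ divide $M$ for $1\leq k<n$. The set $S$ is closed under multiplication. If $n=2$ then $M=6$ and $\eps=1/37$. For $t\in\R$, we write $\|t\|=\dist(t,2\Z)\in[0,1]$.

\subsection{The system of folds}

Let $A=\Z[1/M]$. The \emph{level} $\ell(p)$ of $p\in A$ is the least integer $\ell\geq 0$ for which $M^{\ell}p\in\Z$. Let $\delta(p)=\eps M^{-2\ell(p)}$, and let
\[
J(p)=\begin{cases}\R & \text{if $p\in\Z$,}\\ [p-\delta(p),\,p+\delta(p)] & \text{if $p\in A\setminus\Z$.}\end{cases}
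\]
The \emph{fold at $p$} is the reflection $s\mapsto 2p-s$ of $J(p)$.

\begin{lem}\label{lem:folds}
Let $p,q\in A$.
\begin{enumerate}[(a)]
\item If $\ell(p)<\ell(q)$, then $J(q)$ contains neither of the points $p\pm\delta(p)$, and so $J(q)$ is either contained in $J(p)$ or disjoint from it. In particular, if $q\notin\Z$ then $J(q)$ contains no point of $\Z\pm\eps$.
\item If $m\in S\cup\{M\}$, then $mJ(p)\subset J(mp)$.
\item If $p\notin\Z$, then $J(p)$ contains no integer. The union $Z$ of the intervals $J(p)$, where $p\in A\cap(0,1)$, has Lebesgue measure at most $\eps/2$.
\end{enumerate}
\end{lem}

\begin{proof}\mbox{}
\begin{enumerate}[(a)]
\item Let $e=\max\{2\ell(p),\ell(q)\}$, so that $e<2\ell(q)$. Since $1/\eps$ is an integer, $p\pm\delta(p)-q$ is an integer multiple of $\eps M^{-e}$. It is non-zero, because $1/\eps$ is greater than $1$ and prime to $M$, which implies that $\delta(p)\notin A$. Its absolute value is therefore at least $\eps M^{-e}>\delta(q)$. For the last assertion, take $p\in\Z$.
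\item We may write $m=2^jM^r$, where $0\leq j\leq r$, so $m\leq M^{2r}$. If $mp\in\Z$, there is nothing to prove. If not, then $1\leq\ell(mp)\leq\ell(p)-r$, and hence $m\delta(p)\leq\delta(mp)$.
\item The first assertion holds because $\delta(p)<M^{-\ell(p)}\leq\dist(p,\Z)$. There are fewer than $M^{\ell}$ points of level $\ell$ in $(0,1)$, so the measure of $Z$ is at most $\sum_{\ell\geq 1}2\eps M^{-\ell}=2\eps/(M-1)\leq\eps/2$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The pseudo-metric $d_0$}

\begin{defns}
A function $\psi\colon\R\to\R$ is \emph{admissible} if it is $1$-Lipschitz, and $\psi(2p-s)=\psi(s)$ for all $p\in A$ and $s\in J(p)$. A subset $W$ of $\R$ is \emph{saturated} if $2p-s\in W$ for all $p\in A$ and $s\in J(p)\cap W$. For $s,t\in\R$, let
\[
d_0(s,t)=\sup\{|\psi(s)-\psi(t)| \mid \text{$\psi$ is admissible}\}.
\]
\end{defns}

Then $d_0$ is a pseudo-metric, $d_0(s,t)\leq|s-t|$, and a function is admissible if and only if it is $1$-Lipschitz for $d_0$. The folds at the integers show that $d_0(t,\|t\|)=0$. So $d_0$ is totally bounded, and is $2$-periodic in each variable.

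\begin{prop}\label{prop:d0}
Let $s,t\in\R$.
\begin{enumerate}[(a)]
\item $d_0$ is a tree pseudo-metric.
\item $d_0(ms,mt)\leq m\,d_0(s,t)$ for all $m\in S\cup\{M\}$.
\item $d_0(s,t)\geq\bigl|\|s\|-\|t\|\bigr|-\eps/2$.
\item If $1\leq k<n$ and $d_0(t,2^kt)=0$, then $Mt\in\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
First note that if $p\in A\setminus\Z$, then $\|p\|$ has the same level as $p$. By Lemma~\ref{lem:folds}(c), the map $\|\cdot\|$ sends $J(p)$ isometrically onto $J(\|p\|)$, and it carries the fold at $p$ to the fold at $\|p\|$.
\begin{enumerate}[(a)]
\item Let $\ell\geq 1$, and subdivide $[0,1]$ into edges of length $\eps M^{-2\ell}$. If $p\in A\cap(0,1)$ and $\ell(p)\leq\ell$, then $p$ and the end points of $J(p)$ are vertices. For each of these finitely many points $p$ in turn, identify the edges that are exchanged by the fold at $p$, one pair at a time, working outwards from $p$. At each step, the two edges have a common initial vertex in the graph obtained so far. So the step either does nothing, or is a fold in the sense of Stallings~\cite{St}, and it transforms a tree into a tree. We thus obtain a finite tree $T_\ell$. Let $d^{(\ell)}$ be the pull-back of its path metric under $\R\to[0,1]\to T_\ell$. This is a tree pseudo-metric.

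A function on $\R$ is $1$-Lipschitz for $d^{(\ell)}$ if and only if it is $1$-Lipschitz and invariant under the folds at the points of level at most $\ell$. It follows that the sequence $(d^{(\ell)})_{\ell\geq 1}$ is non-increasing and bounded below by $d_0$. Its limit $d'$ is a tree pseudo-metric. Each function $d'(\cdot,t)$ is admissible, so $d'\leq d_0$, and thus $d'=d_0$.

\item If $\psi$ is admissible, then so is $t\mapsto\psi(mt)/m$ by Lemma~\ref{lem:folds}(b).

\item Let $\beta(t)$ be the measure of $[0,\|t\|]\setminus Z$. The function $\beta$ is $1$-Lipschitz, is invariant under the folds at the integers, and is constant on $J(p)$ for all $p\in A\setminus\Z$. So it is admissible, and the inequality follows from Lemma~\ref{lem:folds}(c).

\item Let $r\geq 0$, and let $u=M^rt$. By~(b), $d_0(u,2^ku)=0$, so $\bigl|\|u\|-\|2^ku\|\bigr|\leq\eps/2$ by~(c). Hence one of the numbers $(2^k\pm 1)u$ lies within $\eps/2$ of an integer. Since $2^k\pm 1$ divides $M$, we obtain:
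\[
\dist(M^{r+1}t,\Z)\leq \frac{M\eps}{2}<\frac{1}{2M}\quad\text{for all $r\geq 0$.}
\]
But if $\dist(x,\Z)<1/(2M)$, then $\dist(Mx,\Z)=M\dist(x,\Z)$. So $M^r\dist(Mt,\Z)<1/(2M)$ for all $r\geq 0$, and $Mt\in\Z$.\qedhere
\end{enumerate}
\end{proof}

The following observation will provide further lower bounds for $d_0$.

\begin{lem}\label{lem:sign}
Let $W\subset\R$ be saturated, and let $\psi$ be a non-negative admissible function that vanishes on the boundary $\partial W$. Then $d_0(s,u)\geq\psi(s)+\psi(u)$ for all $s\in W$ and $u\notin W$.
\end{lem}

\begin{proof}
Consider the function that is equal to $\psi$ on $W$ and to $-\psi$ elsewhere. It is invariant under the folds because $W$ is saturated. It is $1$-Lipschitz because any segment that joins $W$ to its complement meets $\partial W$. Hence it is admissible, which proves the inequality.
\end{proof}

\section{Commutative $n$-valued maps of a dendrite and of the disc}\label{sec:split}

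By Proposition~\ref{prop:d0}(d), the points $t,2t,\ldots,2^{n-1}t$ can only collide when $Mt$ is an integer. In Section~\ref{sec:colour}, we colour the non-zero integers so as to tell these points apart. In Section~\ref{sec:blocks}, we show that differently-coloured intervals are identified by the folds only inside pieces that are attached to the rest of the tree at a single point. In Section~\ref{sec:d}, we split these pieces according to colour, and in Section~\ref{sec:proofs}, we deduce the main results.

\subsection{A colouring of the integers}\label{sec:colour}

Every non-zero integer $x$ may be written uniquely as $x=M^{\nu(x)}w$, where $\nu(x)\geq 0$, and $w$ is an integer that is not divisible by $M$. The \emph{colour} of $x$ is the element
\[
c(x)=(\nu(x)\bmod n,\ \pm w\bmod M^2)
\]
of the finite set $C=(\Z/n\Z)\times\bigl((\Z/M^2\Z)/\{\pm 1\}\bigr)$.

\begin{lem}\label{lem:colour}
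Let $x$ be a non-zero integer.
\begin{enumerate}[(a)]
\item If $x'\equiv\pm x \pmod{M^{\nu(x)+2}}$, then $x'\neq 0$ and $c(x')=c(x)$.
\item If $1\leq k<n$, then $c(2^kx)\neq c(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part~(a) is immediate. For~(b), since $2^kx$ divides $M^kx$, we have $\nu(x)\leq\nu(2^kx)\leq\nu(x)+k$. Suppose that the two colours agree. Then $\nu(2^kx)=\nu(x)$ because $k<n$, and so $M^2$ divides one of the integers $(2^k\pm 1)w$. It therefore divides $Mw$, which contradicts the fact that $M$ does not divide $w$.
\end{proof}

\subsection{Blocks}\label{sec:blocks}

Let $m\in S$. Since $M$ is even, $\frac1m\Z\subset A$. The set $N_m=\{t\in\R\mid\dist(mt,\Z)<\eps\}$ is the union of the open intervals
\[
I_m(p)=(p-\eps/m,\,p+\eps/m),\quad\text{where $p\in\tfrac1m\Z$,}
\]
and their closures are pairwise disjoint. We say that $p,p'\in\frac1m\Z$ are \emph{adjacent} if there exists $q\in\frac1m\Z$ such that $p'=2q-p$ and $J(q)$ meets $I_m(p)$. This relation is symmetric.

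\begin{defn}
An \emph{$m$-block} is a set of the form $W=\bigcup_{p\in P}I_m(p)$, where $P$ is a class of the equivalence relation on $\frac1m\Z$ generated by adjacency. The elements of $P$ are the \emph{centres} of $W$.
\end{defn}

The $m$-blocks partition $N_m$. The boundary of an $m$-block consists of the end points of its intervals, and is disjoint from $N_m$. From now on, we take $o=1+\eps$ as our basepoint.

\begin{prop}\label{prop:blocks}
Let $m\in S$, and let $W$ be an $m$-block. Then $W$ is saturated, and it satisfies at least one of the following conditions:
\begin{enumerate}[(i)]
\item the integers $mp$, where $p$ is a centre of $W$, are non-zero and all have the same colour.
\item $o\notin W$, and $d_0(v,v')=0$ for all $v,v'\in\partial W$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p$ be a centre of $W$, let $q\in A$, and let $s\in J(q)\cap I_m(p)$. If $mq\in\Z$, then $2q-p$ is adjacent to $p$, and $2q-s\in I_m(2q-p)\subset W$. If $mq\notin\Z$, then $mJ(q)$ contains no point of $\Z\pm\eps$ by Lemma~\ref{lem:folds}(a) and~(b). So $J(q)$ contains no end point of $I_m(p)$, from which we see that $2q-s\in J(q)\subset I_m(p)$. Thus $W$ is saturated.

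Now suppose that $q\in\frac1m\Z$, and that $J(q)$ meets $I_m(p)$. We claim that:
\begin{equation}\label{eq:levels}
q=p,\quad\text{or}\quad q\in\Z,\quad\text{or}\quad 2\ell(q)<\ell(p).
\end{equation}
If $q\neq p$ and $q\notin\Z$, then $1/m\leq|p-q|$, and so
\[
|p-q|<\delta(q)+\eps/m\leq\eps M^{-2\ell(q)}+\eps|p-q|.
\]
Since $\eps<1/2$, this gives $0<|p-q|<M^{-2\ell(q)}$. Hence $p\notin M^{-2\ell(q)}\Z$, which proves the claim.

Let $\ell=\ell(p)$, and let $h=\lfloor\ell/2\rfloor$. By~\eqref{eq:levels}, every point $p'$ that is adjacent to $p$ satisfies
\begin{equation}\label{eq:cong}
p'\in\pm p+M^{-h}\Z.
\end{equation}
Either $h<\ell$ or $h=\ell=0$, and in both cases $\ell(p')=\ell$. By induction, every centre $p'$ of $W$ has level $\ell$ and satisfies~\eqref{eq:cong}. We consider two cases.

\begin{enumerate}[(A)]
\item Suppose that $m<M^{2\ell}$. Then $\ell\geq 1$, so $p\notin\Z$, and $mp\neq 0$. Write $m=2^jM^r$, where $r\geq 4j+8$. We have $r<2\ell$, and hence
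\[
\ell-h\geq\ell/2>r/4\geq j+2.
\]
Let $\nu=\nu(mp)$. The number $M^{j+r-\nu}p=(M/2)^j\,mp/M^{\nu}$ is an integer, so $j+r-\nu\geq\ell$. Therefore $\nu+2\leq r-\ell+j+2\leq r-h$. By~\eqref{eq:cong}, every centre $p'$ satisfies $mp'\equiv\pm mp\pmod{M^{r-h}}$, and Lemma~\ref{lem:colour}(a) shows that~(i) holds.

\item Suppose that $m\geq M^{2\ell}$. Then for every centre $p$, the closure of $I_m(p)$ is contained in $J(p)$, and the fold at $p$ exchanges the end points of $I_m(p)$. Let $p'=2q-p$, where $q\in\frac1m\Z$ and $J(q)$ meets $I_m(p)$. In each of the three cases of~\eqref{eq:levels}, we have $J(p)\subset J(q)$, using Lemma~\ref{lem:folds}(a) in the third. So the fold at $q$ sends the end points of $I_m(p)$ to those of $I_m(p')$. It follows that any two points of $\partial W$ are at $d_0$-distance zero. Finally, if $\ell\geq 1$, then no interval $J(p)$, where $p$ is a centre, contains $o$ by Lemma~\ref{lem:folds}(a). If $\ell=0$, then every point of $W$ is at distance less than $\eps$ from $\Z$. In both cases $o\notin W$, and~(ii) holds.\qedhere
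\end{enumerate}
\end{proof}

\subsection{The pseudo-metric $d$}\label{sec:d}

Let $L=[1,\infty)$. For $m\in S$ and $t\in\R$, let
\[
\rho_m(t)=\inf\{d_0(t,u)\mid u\in\R\setminus N_m\}.
\]
The function $\rho_m$ is admissible, it vanishes outside $N_m$, and $0\leq\rho_m\leq\eps/m$. If $t\in L\cap N_m$, the integer nearest to $mt$ is positive, and we denote its colour by $c_m(t)$. We say that $s,t\in L$ are \emph{$m$-opposed} if they both belong to $N_m$ and $c_m(s)\neq c_m(t)$.

Let $Y$ be the star that has one leg of length $1$ for each element of $C$, with its path metric $d_Y$. We define $\varphi_m\colon L\to Y$ by sending $t\in L\cap N_m$ to the point of the leg $c_m(t)$ at distance $\rho_m(t)$ from the central vertex, and by sending the other points of $L$ to the central vertex. Consider the following pseudo-metric on $L$:
\[
d(s,t)=\max\Bigl\{d_0(s,t),\ \sup_{m\in S}d_Y(\varphi_m(s),\varphi_m(t))\Bigr\}.
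\]
If $s$ and $t$ are not $m$-opposed, then $d_Y(\varphi_m(s),\varphi_m(t))=|\rho_m(s)-\rho_m(t)|\leq d_0(s,t)$. Hence
\begin{equation}\label{eq:d}
d(s,t)=\sup\bigl(\{d_0(s,t)\}\cup\{\rho_m(s)+\rho_m(t)\mid \text{$m\in S$, and $s,t$ are $m$-opposed}\}\bigr).
\end{equation}

\begin{lem}\label{lem:d}
The pseudo-metric $d$ is totally bounded. Further, for all $s,t\in L$ and $a\in S$, we have $d(s,t)\leq|s-t|$ and $d(as,at)\leq a\,d(s,t)$.
\end{lem}

\begin{proof}
The image of $\varphi_m$ has diameter at most $2\eps/m$. So $d$ is the uniform limit of the pseudo-metrics obtained by retaining only finitely many $m$ in its definition. These are totally bounded because $d_0$ is totally bounded and $Y$ is compact, and thus so is $d$.

If $s$ and $t$ are $m$-opposed, they lie in different components of $N_m$, so there exists $u\notin N_m$ between them. Then $\rho_m(s)+\rho_m(t)\leq|s-u|+|u-t|=|s-t|$, and the first inequality follows from~\eqref{eq:d}.

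If $u\notin N_{am}$ then $au\notin N_m$, so $\rho_m(as)\leq a\rho_{am}(s)$ by Proposition~\ref{prop:d0}(b). If $as$ and $at$ are $m$-opposed, then $s$ and $t$ are $am$-opposed, and since $am\in S$, we obtain:
\[
\rho_m(as)+\rho_m(at)\leq a\bigl(\rho_{am}(s)+\rho_{am}(t)\bigr)\leq a\,d(s,t).
\]
Together with~\eqref{eq:d} and Proposition~\ref{prop:d0}(b), this proves the second inequality.
\end{proof}

\begin{prop}\label{prop:tree}
$d$ is a tree pseudo-metric.
\end{prop}

\begin{proof}
Let $s,t\in L$ be $m$-opposed. If they lie in different $m$-blocks, we may apply Lemma~\ref{lem:sign} to $\rho_m$ and to the block of $s$, which gives $\rho_m(s)+\rho_m(t)\leq d_0(s,t)$. Such terms may therefore be omitted from~\eqref{eq:d}.

Let us say that an $m$-block $W$ \emph{distinguishes} $s$ and $t$ if it contains both of them and they are $m$-opposed. In this case, $W$ does not satisfy condition~(i) of Proposition~\ref{prop:blocks}, so it satisfies condition~(ii). Choose a point $v_W\in\partial W$. The admissible function $d_0(\cdot,v_W)$ vanishes on $\partial W$, so by Lemma~\ref{lem:sign} and the triangle inequality,
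\begin{equation}\label{eq:cut}
d_0(x,u)=d_0(x,v_W)+d_0(v_W,u)\quad\text{for all $x\in W$ and $u\in\R\setminus W$.}
\end{equation}
Let $h_W=d_0(o,v_W)$. Since $v_W\notin N_m$, $W\subset N_m$ and $o\notin W$, equation~\eqref{eq:cut} implies that
\begin{equation}\label{eq:depth}
\rho_m(x)=d_0(x,v_W)=d_0(o,x)-h_W\quad\text{for all $x\in W$.}
\end{equation}
A block that distinguishes two points does not contain $o$, so $d(o,x)=d_0(o,x)$ for all $x\in L$. Let $(\cdot|\cdot)$ and $(\cdot|\cdot)_0$ denote the Gromov products at $o$ for $d$ and $d_0$ respectively. By~\eqref{eq:d} and~\eqref{eq:depth}, for all $s,t\in L$ we have:
\begin{equation}\label{eq:gromov}
(s|t)=\inf\bigl(\{(s|t)_0\}\cup\{h_W\mid\text{$W$ distinguishes $s$ and $t$}\}\bigr),
\end{equation}
where $W$ ranges over the $m$-blocks for all $m\in S$.

Now let $s,t,u\in L$, and let $\mu=\min\{(s|u),(u|t)\}$. By~\eqref{eq:gromov} and Proposition~\ref{prop:d0}(a), $\mu\leq\min\{(s|u)_0,(u|t)_0\}\leq(s|t)_0$. Let $W$ be an $m$-block that distinguishes $s$ and $t$. If $u\in W$, then $c_m(u)$ differs from at least one of $c_m(s)$ and $c_m(t)$. So $W$ distinguishes $u$ from $s$ or from $t$, and $\mu\leq h_W$. If $u\notin W$, then by~\eqref{eq:cut},
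\[
\mu\leq(s|u)_0=\tfrac12\bigl(h_W+d_0(o,u)-d_0(v_W,u)\bigr)\leq h_W.
\]
We conclude from~\eqref{eq:gromov} that $\mu\leq(s|t)$, as required.
\end{proof}

It remains to check that the coincidences have disappeared, and that none reappear in the completion. Let $H=M^{4n+4}$. Note that $2^jH\in S$ for $0\leq j<n$.

\begin{prop}\label{prop:sep}
If $1\leq k<n$, then $\inf_{t\in L}d(t,2^kt)>0$.
\end{prop}

\begin{proof}
Suppose that $(t_i)$ is a sequence in $L$ for which $d(t_i,2^kt_i)\to 0$. Passing to a subsequence, we may find integers $z_i$ such that $t_i-2z_i$ converges to a real number $t$. Since $d_0$ is continuous and $2$-periodic in each variable, and $d_0\leq d$ on $L$, we have $d_0(t,2^kt)=0$. So $Ht\in\Z$ by Proposition~\ref{prop:d0}(d).

The integers $x_i=Ht+2Hz_i$ satisfy $Ht_i-x_i\to 0$. Hence for all large $i$, $x_i$ is positive, the points $t_i$ and $2^kt_i$ belong to $N_H$, and $c_H(t_i)=c(x_i)$ and $c_H(2^kt_i)=c(2^kx_i)$. By Lemma~\ref{lem:colour}(b), these points are $H$-opposed, so $d(t_i,2^kt_i)\geq\rho_H(t_i)$. As $\rho_H$ is continuous and $2$-periodic, it follows that $\rho_H(t)=0$.

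On the other hand, if $u\notin N_H$ then $\eps\leq\|Hu\|\leq 1-\eps$, while $\|Ht\|\in\{0,1\}$. By Proposition~\ref{prop:d0}(b) and~(c), $H\,d_0(t,u)\geq d_0(Ht,Hu)\geq\eps/2$. Thus $\rho_H(t)\geq\eps/(2H)$, which is a contradiction.
\end{proof}

\subsection{The proofs of Theorems~\ref{th:dendrite} and~\ref{th:disc}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:dendrite}]
Let $X$ be the completion of $(L,d)$. By Lemma~\ref{lem:d}, $X$ is compact, and the natural function $\theta\colon L\to X$ is continuous for the usual topology of $L$. Its image is dense, so $X$ is connected. By Proposition~\ref{prop:tree} and~(T1), $X$ is a compact real tree.

For $i=1,\ldots,n$, define $\alpha_i\colon L\to L$ by $\alpha_i(t)=2^{i-1}Ht$. These functions commute, and they are Lipschitz for $d$ by Lemma~\ref{lem:d}. If $i<j$ then $\alpha_j(t)=2^{j-i}\alpha_i(t)$, so condition~(c) of Proposition~\ref{prop:crit} holds by Proposition~\ref{prop:sep}. We thus obtain a map $(f_1,\ldots,f_n)\colon X\to F_n(X)$ whose coordinates are Lipschitz and commute pairwise.

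To make the branches surjective, let $f=f_1\circ\cdots\circ f_n$, and let $D=\bigcap_{r\geq 0}f^r(X)$. As a decreasing intersection of continua, $D$ is non-empty, compact and connected, so it is a compact real tree by~(T1). By commutativity, $f_i(D)\subset D$ for all $i$, and by compactness, $f(D)=D$. Since $f$ may be written with $f_i$ as its outermost factor, $f_i(D)=D$. The restrictions of the $f_i$ to $D$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:disc}]
Let $E$ be a space that contains a copy of $\D^2$, and let $D$ and $f_1,\ldots,f_n$ be given by Theorem~\ref{th:dendrite}. By~(T2), we may suppose that $D\subset E$, and there is a retraction $\pi\colon E\to D$. Let $g_i=f_i\circ\pi$, considered as a self-map of $E$. Then
\[
g_i\circ g_j=f_i\circ f_j\circ\pi=f_j\circ f_i\circ\pi=g_j\circ g_i,
\]
and $(g_1,\ldots,g_n)$ takes its values in $F_n(D)\subset F_n(E)$.
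\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:horn}]
A point has the coincidence property, and so does a segment, as we saw in the introduction. Any other non-empty compact convex set contains a non-degenerate triangle, and we apply Theorem~\ref{th:disc} with $n=2$.
\end{proof}

\begin{rem}
Let $K$ be the inverse limit of copies of $D$ with bonding map $f_1$. Then $K$ is a tree-like continuum, and $(x_r)_{r\geq 0}\mapsto(f_2(x_{r+1}))_{r\geq 0}$ is a self-map of $K$. It has no fixed point, since such a point would satisfy $f_2(x_1)=x_0=f_1(x_1)$. So Theorem~\ref{th:dendrite} implies the result of~\cite{Be}, with an example that arises from a single dendrite and a single pair of maps.
\end{rem}

\section{Smooth commutative $n$-valued maps of $\D^k$, $k\geq 3$}\label{sec:smooth}

This section is independent of Sections~\ref{sec:fold} and~\ref{sec:split}. Let $p,q\geq n$ be distinct primes, and let $G$ be the cyclic group of order $pq$ generated by the isometry $\gamma(z,w)=(e^{2\pi i/p}z,e^{2\pi i/q}w)$ of the unit sphere $\Sph^3\subset\C^2$. The maps $\gamma,\gamma^2,\ldots,\gamma^{n-1}$ have no fixed points, and $G$ acts freely on the connected open set $\Omega=\{(z,w)\in\Sph^3\mid zw\neq 0\}$.

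\begin{lem}\label{lem:cf}
There exists a smooth $G$-equivariant map $h\colon\Sph^3\to\Sph^3$ that is not surjective.
\end{lem}

\begin{proof}
We first recall the construction in~\cite{CF} of an equivariant map of degree zero. Choose positive integers $a$ and $b$ such that $a\equiv 1\pmod p$, $q\mid a$, $b\equiv 1\pmod q$ and $p\mid b$. The normalisation of $(z,w)\mapsto(z^a,w^b)$ is equivariant, and its degree $ab$ is divisible by $pq$. By modifying it equivariantly on the $pq$ translates of a small ball in $\Omega$, we may change its degree by any multiple of $pq$. So there is an equivariant map $h$ of degree zero. Any equivariant map may be approximated uniformly by smooth equivariant maps (approximate in $\C^2$, average over $G$ and normalise), so we may suppose that $h$ is smooth.

Let $y\in\Omega$ be a regular value of $h$. We may assume that the finite set $h^{-1}(y)$ is non-empty. It is contained in $\Omega$, and its points lie in distinct orbits. By general position, there is a smooth arc in $\Omega$ through these points that projects injectively to the $3$-manifold $\Omega/G$. A thin neighbourhood of this arc is a closed ball $B$ whose translates are pairwise disjoint, and so $B\cap h^{-1}(Gy)=h^{-1}(y)$. The class of $h|_{\partial B}$ in $H_2(\Sph^3\setminus Gy)$ is $\deg(h)$ times that of a small sphere around $y$, and hence is zero. Since $\Sph^3\setminus Gy$ is simply connected, the Hurewicz theorem shows that $h|_{\partial B}$ extends to a map $B\to\Sph^3\setminus Gy$. Replacing $h$ by this extension on $B$, and equivariantly on the translates of $B$, we obtain an equivariant map whose image does not contain $y$. A sufficiently close smooth equivariant approximation has the same property.
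\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Let $h$ be given by Lemma~\ref{lem:cf}. Its image is compact and $G$-invariant. We identify $\D^3$ diffeomorphically with the complement in $\Sph^3$ of an open round ball that is disjoint from this image. For $i=1,\ldots,n$, the map $f_i=\gamma^{i-1}\circ h$ restricts to a smooth self-map of $\D^3$, and $f_i\circ f_j=\gamma^{i+j-2}\circ h\circ h=f_j\circ f_i$. If $i<j$, then $\gamma^{j-i}$ has no fixed point, so $(f_1,\ldots,f_n)$ takes its values in $F_n(\D^3)$. If $k>3$, we compose the $f_i$ with the orthogonal projection $\D^k\to\D^3$, as in the proof of Theorem~\ref{th:disc}.
\end{proof}

\begin{thebibliography}{Boy}

\bibitem[Be]{Be} D.~P.~Bellamy, A tree-like continuum without the fixed-point property, \emph{Houston J. Math.} \textbf{6} (1980), 1--13.

\bibitem[Bor]{Bor} K.~Borsuk, \emph{Theory of retracts}, Monografie Matematyczne \textbf{44}, PWN, Warsaw, 1967.

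\bibitem[Boy]{Boy} W.~M.~Boyce, Commuting functions with no common fixed point, \emph{Trans. Amer. Math. Soc.} \textbf{137} (1969), 77--92.

\bibitem[Br]{Br} R.~F.~Brown, A good question won't go away: an example of mathematical research, \emph{Amer. Math. Monthly} \textbf{128} (2021), 62--68.

\bibitem[CF]{CF} P.~E.~Conner and E.~E.~Floyd, On the construction of periodic maps without fixed points, \emph{Proc. Amer. Math. Soc.} \textbf{10} (1959), 354--360.

\bibitem[Ev]{Ev} S.~N.~Evans, \emph{Probability and real trees}, Lecture Notes in Mathematics \textbf{1920}, Springer, Berlin, 2008.

\bibitem[GG]{GG} D.~L.~Gon\c{c}alves and J.~Guaschi, Fixed points of $n$-valued maps, the fixed point property and the case of surfaces -- a braid approach, \emph{Indag. Math.} \textbf{29} (2018), 91--124.

\bibitem[HH]{HH} R.~Hern\'andez-Guti\'errez and L.~C.~Hoehn, A fixed-point-free map of a tree-like continuum induced by bounded valence maps on trees, \emph{Colloq. Math.} \textbf{151} (2018), 305--316.

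\bibitem[Ho]{Ho} W.~A.~Horn, Some fixed point theorems for compact maps and flows in Banach spaces, \emph{Trans. Amer. Math. Soc.} \textbf{149} (1970), 391--404.

\bibitem[Hu]{Hu} J.~P.~Huneke, On common fixed points of commuting continuous functions on an interval, \emph{Trans. Amer. Math. Soc.} \textbf{139} (1969), 371--381.

\bibitem[Mc]{Mc} E.~L.~McDowell, Coincidence values of commuting functions, \emph{Topology Proc.} \textbf{34} (2009), 365--384.

\bibitem[Mi]{Mi} P.~Minc, A tree-like continuum admitting fixed point free maps with arbitrarily small trajectories, \emph{Topology Appl.} \textbf{46} (1992), 99--106.

\bibitem[MO]{MO} Two commuting mappings in the disk, question on MathOverflow, 2009.

\bibitem[Na]{Na} S.~B.~Nadler, Jr., \emph{Continuum theory: an introduction}, Marcel Dekker, New York, 1992.

\bibitem[OR]{OR} L.~G.~Oversteegen and J.~T.~Rogers, Jr., Fixed-point-free maps on tree-like continua, \emph{Topology Appl.} \textbf{13} (1982), 85--95.

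\bibitem[St]{St} J.~R.~Stallings, Topology of finite graphs, \emph{Invent. Math.} \textbf{71} (1983), 551--565.

\end{thebibliography}

\end{document}
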